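\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[arrow,matrix]{xy}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title{The greek letter construction and the $K(n)$--local sphere in almost all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the $n$th monochromatic layer with the $K(n)$--localization, at every prime and every height. Once the denominators are bounded, the comparison map is injective and has dense image in all degrees outside a thin set. This holds for the homotopy groups of every finite spectrum and for every line of the Adams--Novikov $E_2$--term of the sphere. Thus Lubin--Tate theory generically detects the greek letter construction in all filtrations, and the construction generically accounts for the whole $K(n)$--local $E_2$--term.
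\end{abstract}

\section{Introduction and statement of the results}

The chromatic approach to the stable homotopy groups of spheres rests on a recipe for producing infinite families. Fix a prime $p$ and write
$$H^{s,k}(Z)=\mathrm{Ext}^{s,2k}_{BP_*BP}(BP_*,Z),$$
so that $H^{*,*}(BP_*)$ is the $E_2$--term of the Adams--Novikov spectral sequence; we call $k$ the \emph{weight}. Put $N^n=BP_*/(p^\infty,\dots,v_{n-1}^\infty)$ and $M^n=v_n^{-1}N^n$. The universal greek letter map of Miller, Ravenel and Wilson \cite{MRW} is the $n$--fold connecting homomorphism
$$\eta\colon H^{s,k}(N^n)\longrightarrow H^{s+n,k}(BP_*).$$
Call $J=(p^{a_0},v_1^{a_1},\dots,v_{n-1}^{a_{n-1}})$ \emph{regular of height $n$} if each generator is primitive modulo the preceding ones. Division by the product of the generators, $x\mapsto x/J$, identifies $BP_*/J$ with the annihilator of $J$ in $N^n$, up to a shift of weight. Some power of $v_n$ is primitive modulo $J$, so every class in $H^s(BP_*/J)$ gives rise to a periodic family in the $E_2$--term. The recipe leaves two questions open: are the resulting elements nonzero, and how much do they account for?

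At height two, modular forms give a way to see these elements. The beta family was determined in \cite{MRW} for odd $p$ and in \cite{Shi} for $p=2$. Laures' $f$--invariant embeds the 2--line into a quotient of the ring of divided congruences \cite{Lau}. Its values on the beta family were found by Behrens and Laures for $p\geq5$ \cite{BL} and by von Bodecker for $p=2$ \cite{vB}, who carried out the greek letter construction on modular forms of level three. For $p\geq5$ the entire height two layer is known \cite{SY}. At height three, the gamma family is nonzero for odd $p$ \cite{MRW}, and certain products have been detected in the cohomology of the stabilizer algebra \cite{KS}. These results rest on explicit calculations, and very little is known beyond them; see the introduction of \cite{CD} for a recent account.

In this paper we treat both questions at all heights and primes. Let $E$ be Lubin--Tate theory of height $n$ and $\G_n$ the extended stabilizer group. Performing the greek letter construction in $E_*$--modules gives the lower arrow of the diagram
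\begin{equation}\label{diagram}
\vcenter{\xymatrix{
H^{s,k}(N^n)\ar[r]^-{\eta}\ar[d]&H^{s+n,k}(BP_*)\ar[d]\\
H^{s,k}(M^n)\ar[r]^-{c}&H^{s+n}(\G_n,E_{2k}).}}
\end{equation}
Its topological counterpart is the map $M_nX\to L_{K(n)}X$, where $M_nX$ is the fibre of $L_nX\to L_{n-1}X$. The source of $c$ is a colimit over the ideals $J$ and the target is a limit over them. We show that $c$ is generically as close to an isomorphism as this allows.

Call a set of integers \emph{thin} if there is a constant $C$ such that, for every sufficiently large power $\ell$ of $p$, the set is contained in a periodic set of period at most $\ell^C$ and density at most $\ell^{-1/2}$. A thin set meets every interval of length $N$ in $O(N^{1-\delta})$ elements, for some $\delta>0$. Moreover, every arithmetic progression contains an infinite subprogression which avoids it.

\begin{thm}\label{alg}
Let $J$ be regular of height $n\geq1$, and let $s\in\Z$. For all $k$ outside a thin set:
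\begin{itemize}
\item[\textup{(i)}] $c$ is injective on the image of $H^s(v_n^{-1}BP_*/J)$ in $H^{s,k}(M^n)$;
\item[\textup{(ii)}] $H^{s,k}(M^n)$ and $H^{s+n}(\G_n,E_{2k})$ have the same image in the group $H^{s+n}(\G_n,E_{2k}/J)$.
\end{itemize}
\end{thm}

\begin{thm}\label{top}
Let $Y\to X$ and $X\to Z$ be maps of finite $p$--local spectra, with $Y$ and $Z$ of type at least $n\geq1$. For all $k$ outside a thin set:
\begin{itemize}
\item[\textup{(i)}] $\pi_kL_nY\to\pi_kM_nX$ and $\pi_kL_nY\to\pi_kL_{K(n)}X$ have the same kernel;
\item[\textup{(ii)}] $\pi_kM_nX\to\pi_kL_nZ$ and $\pi_kL_{K(n)}X\to\pi_kL_nZ$ have the same image.
\end{itemize}
\end{thm}

Here we use $M_nY\simeq L_nY$ and $L_nZ\simeq L_{K(n)}Z$. For the families coming from $H^0$, any larger height will do as well:

\begin{thm}\label{higher}
Let $J$ be regular of height $n\geq1$, let $v_n^b$ be primitive modulo $J$ with $b\geq1$, and let $h\geq n$. There is a $\delta>0$ such that, for all but $O(N^{1-\delta})$ of the integers $1\leq t\leq N$, the element $\eta(v_n^{bt}/J)$ has nonzero image in the cohomology of $\G_h$ with coefficients in Lubin--Tate theory of height $h$.
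\end{thm}

Theorem \ref{alg}(ii) generically determines the image of the $E_2$--term of the sphere in its $K(n)$--local version.

\begin{cor}\label{exhaust}
Let $J$ be regular of height $n\geq1$, and let $s\geq0$. For a set of $k>0$ of density one, $H^{s,k}(BP_*)$ and $H^s(\G_n,E_{2k})$ have the same image in $H^s(\G_n,E_{2k}/J)$. If $s<n$, this image is zero for all $k$ outside a thin set.
\end{cor}

Theorem \ref{top}(i) yields families in the stable stems themselves. Write $F^n\pi_k$ for the kernel of $\pi_kS^0_{(p)}\to\pi_kL_{n-1}S^0$.

\begin{cor}\label{stems}
\begin{itemize}
\item[\textup{(i)}] Let $V$ be a generalized Moore spectrum of type $n\geq1$ with top cell $S^d$, and let $v$ be a self map inducing a positive power of $v_n$ in $BP$--homology. For all $t\geq1$ outside a thin set, the composite
$$S^{t|v|}\longrightarrow\Sigma^{t|v|}V\xrightarrow{\ v^t\ }V\longrightarrow S^d$$
is essential, even $K(n)$--locally.
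\item[\textup{(ii)}] For $n\geq2$, every finite abelian $p$--group embeds into $F^n\pi_k/F^{n+1}\pi_k$ for all $k$ in some infinite arithmetic progression.
\end{itemize}
\end{cor}

\begin{rmk}
Exceptional degrees do occur: $c(1/J)=0$, and at height three $\eta$ has a kernel in infinitely many positive degrees, on classes with growing denominators \cite[\S7]{MRW}. We do not prove that a given family has only finitely many exceptional members of positive degree. Nor do we decide which classes survive the Adams--Novikov spectral sequence, or say anything about periodic classes that are seen only telescopically.
\end{rmk}

No cohomology group of $\G_n$ is computed in the proof. We first show that $H^s(\G_n,E_*/J)$ is small: in each degree, its length is polylogarithmic in the exponents of $J$, although the length of $E_0/J$ is polynomial in them. We then show that a failure of injectivity or surjectivity forces a long $v_j$--tower for some $j<n$, and small groups have room for only a few long towers.

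The use of the Frobenius kernel in the first step is in the spirit of \cite{FLS}. For other estimates on the size of the $E_2$--term, see \cite{Bur}. The self maps in Lemma \ref{selfmaps} come from the power trick of Hopkins and Smith \cite{HS}, with the exponents kept track of. We use neither the recent finite generation theorem for the $K(n)$--local sphere \cite{OAI} nor any case of chromatic splitting \cite{BMR}.

\section{Proof of the Theorems}

\subsection{Preliminaries}

Write $A=BP_*$ and $I_j=(p,v_1,\dots,v_{j-1})$. Comodules are graded by weight, so $|v_i|=|t_i|=p^i-1$; shifts are usually suppressed. The letters $\ell$ and $L$ denote powers of $p$ greater than $1$. The letter $C$ denotes constants, which may change from line to line and may depend on the data fixed in the statement being proved, but not on $\ell$, $L$, $D$, $N$ or $k$. A regular ideal has \emph{size at most $L$} if $p^{a_0}\leq L$ and $a_i\leq L$ for $i\geq1$.

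Let $E$ now be Lubin--Tate theory of height $h\geq1$, let $\m$ be the maximal ideal of $E_0$, and put $q=p^h$ and $\G=\G_h=\mathcal O^\times\rtimes\mathrm{Gal}(\F_q/\F_p)$. Here $\mathcal O$ is the maximal order of the division algebra, with uniformizer $\Pi$. For a finitely presented comodule $Z$, set
$$\HH^{s,k}(Z)=H^s\bigl(\G,(E_*\otimes_AZ)_{2k}\bigr).$$
By Landweber exactness this is a $\delta$--functor, and it extends to bounded complexes. If a power of $I_h$ kills $Z$, Morava's change of rings theorem \cite{Dev} gives a natural isomorphism of $\delta$--functors
\begin{equation}\label{morava}
H^{s,k}(v_h^{-1}Z)\cong\HH^{s,k}(Z).
\end{equation}
For $h=n$, the map $c$ of \eqref{diagram} is the colimit over $J$ of the $n$--fold connecting maps $\HH^s(A/J)\to\HH^{s+n}(A)$. Derived tensor products of finitely presented comodules are formed using resolutions by comodules that are finite and free over $A$ \cite{Hov}.

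The central element $1+p^2\in\G$ acts on $E_{2k}$ by $(1+p^2)^{\pm k}$, and it acts trivially on cohomology. Hence, for any regular ideal $K$,
\begin{equation}\label{exponent}
\ell^2\cdot\HH^{s,k}(A/K)=0\qquad\text{if }\ell\nmid k.
\end{equation}

For $j\geq1$, put $J_j(\ell)=(\ell,v_1^\ell,\dots,v_{j-1}^\ell)$, and put $J_0(\ell)=0$.

\begin{lem}\label{primitive}
If $j\geq1$ and $\ell^{j+2}$ divides $b$, then $\eta_R(v_j^b)\equiv v_j^b$ modulo the invariant ideal $(\ell)+I_j^{j\ell}$, which is contained in $J_j(\ell)$.
\end{lem}

\begin{proof}
We have $\eta_R(v_j)\equiv v_j$ modulo $I_j$, and $\ell$ divides $\binom bi$ for $0<i<j\ell$.
\end{proof}

In particular, if $K$ is regular of height $h$ and size at most $L$, then a power of $v_h$ makes $\HH^{s,k}(A/K)$ periodic in $k$, with period $(q-1)L^{h+2}$.

Let $H$ be a graded abelian group with a homogeneous endomorphism $u$. Call a degree $k$ \emph{$m$--exceptional} if
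$$H_k\not\subset uH+\ker u^m\qquad\text{or}\qquad H_k\cap u^mH\cap\ker u\neq0.$$

\begin{lem}\label{towers}
Suppose that $u$ has degree $d>0$ and that every $H_k$ has length at most $B$. Then any $N\geq md$ consecutive degrees include at most $4NB/(m+1)$ which are $m$--exceptional.
\end{lem}

\begin{proof}
If $k$ satisfies the first condition, then $u^iH/u^{i+1}H$ is nonzero in degree $k+id$ for $0\leq i\leq m$. In any one degree, at most $B$ of these quotients are nonzero, and at most $2N$ degrees are involved. So there are at most $2NB/(m+1)$ such $k$. If $k$ satisfies the second condition, then $\ker u^{i+1}/\ker u^i$ is nonzero in degree $k-id$ for $0\leq i\leq m$, and the same count applies.
\end{proof}

\subsection{The size of a line}

Let $P=\F_p[t_1,t_2,\dots]$ and $Q=\F_p[q_0,q_1,\dots]$, with coproduct and coaction
$$t_l\mapsto\sum_it_i\otimes t_{l-i}^{p^i},\qquad q_l\mapsto\sum_iq_i\otimes t_{l-i}^{p^i}\qquad(t_0=1).$$
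Filtering by powers of $(p,v_1,v_2,\dots)$ turns $A$ into $Q$, and gives the algebraic Novikov spectral sequence from $H^*(P,Q/q_0)$ to $H^*(A/p)$ \cite[\S4.4]{Rav}. Since $Q[q_0^{-1}]\cong\F_p[q_0^{\pm1}]\otimes P$ is cofree,
\begin{equation}\label{invariants}
H^0(P,Q)=\F_p[q_0].
\end{equation}

\begin{lem}\label{line}
For each $s$, we have $\dim H^{s,k}(A/p)=O\bigl((\log k)^s\bigr)$ as $k\to\infty$.
\end{lem}

\begin{proof}
For $j\geq0$, define the $j$th grading by $|t_i|=p^j(p^i-1)$ and $|q_i|=p^{i+j}-1$. Let $a^j_s(k)$, for $j\geq1$, be the largest dimension of $H^s(P,Q)$ in a degree $\leq k$ of this grading. Define $\bar a^j_s(k)$, for $j\geq0$, in the same way with $Q/q_0$ in place of $Q$. We show by induction on $s$ that all these functions are $O((\log k)^s)$. The case of $\bar a^0_s$ then proves the lemma. By \eqref{invariants}, $a_0^j=1$.

Let $P'=\F_p[t_1^p,t_2^p,\dots]$ and $G=\F_p[t_1,t_2,\dots]/(t_i^p)$. In $G$ the $t_i$ are primitive. We use the Cartan--Eilenberg spectral sequence
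\begin{equation}\label{CE}
H^a\bigl(P',H^b(G,-)\bigr)\Longrightarrow H^{a+b}(P,-).
\end{equation}

\emph{The comodule $Q/q_0$.} This is a $P'$--comodule. The substitution $q_{i+1}\mapsto q_i$, $t_i^p\mapsto t_i$ identifies it, in the $j$th grading, with the $P$--comodule $Q$ in the $(j+1)$st grading. So $H^b(G,Q/q_0)=H^b(G)\otimes Q/q_0$, and $H^b(G)$ is filtered by trivial comodules. The cohomology of $\F_p[t_i]/t_i^p$ is one-dimensional in each cohomological degree, and at most $\log_2(k+1)$ of the $t_i$ have degree $\leq k$. Thus \eqref{CE} gives
\begin{equation}\label{first}
\bar a^j_s(k)\leq\sum_{b=0}^s\bigl(\log_2(k+1)\bigr)^b\,a^{j+1}_{s-b}(k).
\end{equation}

\emph{The comodule $Q$.} Let $j,s\geq1$. The $G$--coaction is $q_i\mapsto q_i+q_0t_i$. So $H^*(G,Q)$ is computed by the tensor product over $\F_p[q_0]$, for $i\geq1$, of the periodic complexes
$$\F_p[q_0,q_i]\xrightarrow{\ \partial\ }\F_p[q_0,q_i]\xrightarrow{\ \partial^{p-1}\ }\F_p[q_0,q_i]\xrightarrow{\ \partial\ }\cdots,\qquad\partial=q_0\frac{\partial}{\partial q_i}.$$
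On the basis of powers of $q_i$, such a complex splits into $\F_p[q_0,q_i^p]$ in degree zero and two-term complexes whose differential is a unit times $q_0$ or $q_0^{p-1}$. On the latter, $q_0^{p-1}$ is null-homotopic. Therefore $q_0^{p-1}$ kills $H^b(G,Q)$ for $b>0$, and
$$H^0(G,Q)=\bigoplus_{0\leq e<p}q_0^e\,\F_p[q_0^p,q_1^p,\dots].$$

Put $M=H^s(P,Q)$, $d=|q_0|=p^j-1$ and $r=(p-1)s$. By \eqref{CE}, $q_0^rM$ lies in the image of $H^s(P',H^0(G,Q))$. By Frobenius, this last group is the sum over $0\leq e<p$ of copies of $M$, in which degree $k'$ is moved to degree $pk'+ed$. As $d$ is prime to $p$, only one $e$ contributes in each degree. Hence
$$\dim q_0^rM_k\leq a^j_s\bigl((k+rd)/p\bigr).$$
The kernel of $q_0$ on $M$ is a quotient of $H^{s-1}(P,Q/q_0)$. So the kernel of $q_0^r$ on $M_k$ has dimension at most $r\,\bar a^j_{s-1}(k+rd)$, and we obtain
\begin{equation}\label{second}
a^j_s(k)\leq a^j_s\bigl((k+rd)/p\bigr)+r\,\bar a^j_{s-1}(k+rd).
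\end{equation}
Iterating \eqref{second} $O(\log k)$ times brings the argument of the first term down to at most $3rd$. Together with \eqref{first}, this completes the induction.
\end{proof}

\subsection{The passage to Lubin--Tate theory}

In the next two lemmas, $K$ is a regular ideal of height $h$ and size at most $L$ which contains $p$. Furthermore $Z=A/K\otimes_AF$, where $F$ is a comodule that is free of finite rank over $A/p$ on generators with weights in $[0,D]$, and $D\geq L$. The constants do not depend on $K$ or $F$.

\begin{lem}\label{poles}
Every primitive of $v_h^{-1}Z$ of weight $k\geq CD$ lies in $Z$.
\end{lem}

\begin{proof}
An $\F_p$--basis of $v_h^{-1}Z$ is given by the monomials $v^\alpha v_h^jv^\beta e$, where $v^\alpha$ is a monomial in $v_1,\dots,v_{h-1}$ outside $K$, $v^\beta$ is a monomial in $v_{h+1},v_{h+2},\dots$, and $e$ is a generator of $F$. Write $\#\alpha$ and $\#\beta$ for the numbers of factors, so that $\#\alpha\leq hL$. It suffices to show that $|v^\beta|\leq CD$ for all monomials occurring in a primitive, since then $j\geq0$ for $k$ as stated. Multiplying by a primitive power of $v_h$ does not change $\beta$, so we may consider a nonzero primitive $x\in Z$ of arbitrary weight $k$.

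Let $m$ be the least value of $\#\alpha+j+\#\beta$ on the monomials of $x$. The monomials attaining it form a $P$--primitive in the associated graded of $Z$. This associated graded has a finite filtration by subcomodules spanned by monomials, with quotients $q^\alpha e\cdot\F_p[q_h,q_{h+1},\dots]$: filter by the weight of $e$, then by powers of $q_1$, then by powers of $q_2$, and so on. The comodule $\F_p[q_h,q_{h+1},\dots]$ is a Frobenius twist of $Q$, so by \eqref{invariants} its primitives are $\F_p[q_h]$. Hence one of the monomials attaining $m$ has $\beta=0$, and so $k\leq(q-1)m+D$.

For any monomial of $x$ we now have
$$(q-1)j+|v^\beta|\leq k\leq(q-1)(\#\alpha+j+\#\beta)+D.$$
Since $(q-1)\#\beta\leq|v^\beta|/2$, it follows that $|v^\beta|\leq2(qhL+D)\leq CD$.
\end{proof}

\begin{lem}\label{efface}
For each $s$ there is a $C$ such that $H^{s,k}(Z)\to\HH^{s,k}(Z)$ is onto for all $k\geq D^C$.
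\end{lem}

\begin{proof}
The case $s=0$ follows from Lemma \ref{poles} and \eqref{morava}. For $s>0$ we shift dimensions. Put $S_m=1+\Pi^{m+1}\mathcal O$ and $S=S_0$. On the modules at hand, restriction from $\G$ to $S$ is injective in cohomology, by Galois descent and because $S$ has index prime to $p$ in $\mathcal O^\times$.

Each $(E_*\otimes Z)_{2k}$ has an $S$--stable filtration with at most $D+1$ steps, whose quotients are sums of modules $E_{2k'}/K$. These have $\F_q$--dimension at most $L^{h-1}$, and the pro--$p$ group $S$ acts unipotently on them. Let $e$ be minimal with $p^e\geq(D+1)L^{h-1}$. Then $g^{p^e}-1=(g-1)^{p^e}$ acts as zero on $E_*\otimes Z$ for all $g\in S$. Hence the group $U=1+p^{e+2}\mathcal O$, which consists of $p^e$th powers, acts trivially. This group is uniform, so $H^*(U,\F_p)$ is exterior on $\mathrm{Hom}(U,\F_p)$ \cite[Ch.~V]{Laz}. Thus restriction to $U^p=S_m$, where $m=h(e+3)-1$, is zero in positive degrees. We conclude that
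\begin{equation}\label{restriction}
H^s(S,E_*\otimes Z)\to H^s(S_m,E_*\otimes Z)\quad\text{is zero.}
\end{equation}

Next consider the $S$--algebra $E_*/\m\otimes_ABP_*BP=(E_*/\m)[t_1,t_2,\dots]$, and rescale the $t_i$ to degree zero by units of $E_*/\m$. The coproduct of $t_i$ differs from $t_i\otimes1+1\otimes t_i$ by tensors of nonconstant monomials in $t_1,\dots,t_{i-1}$. So $S_{i-1}$ fixes $t_1,\dots,t_{i-1}$ and acts on $t_i$ by translations, through an isomorphism $S_{i-1}/S_i\cong\F_q$. Since $\sum_{a\in\F_q}(t_i+a)^{q-1}=-1$, the element
$$\epsilon=\prod_{i=1}^m\bigl(-t_i^{q-1}\bigr)$$
is fixed by $S_m$ and has trace $1$ from $S_m$ to $S$. The $L$th power map is a well-defined equivariant ring homomorphism from $(E_*/\m)[t_1,\dots]$ to $(E_*/K)[t_1,\dots]$. So $\epsilon^L$ has the same two properties in the latter ring.

Let $T\subset BP_*BP/p$ be the $A/p$--span of the $L$th powers of the monomials in the $t_i$ of weight at most $qp^{m+1}$. This is a subcomodule containing $1$. Its generators have weight at most $D^C$, and $\epsilon^L\in E_*/K\otimes T$. For $x\in H^s(S,E_*\otimes Z)$, the image of $x$ in $H^s(S,E_*\otimes Z\otimes T)$ is
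$$x\cup\mathrm{tr}(\epsilon^L)=\mathrm{tr}\bigl(\mathrm{res}(x)\cup\epsilon^L\bigr),$$
which vanishes by \eqref{restriction}. With $\bar T=T/(A/p)$, the connecting map $\HH^{s-1}(Z\otimes\bar T)\to\HH^s(Z)$ is therefore onto. The comodule $Z\otimes\bar T$ has the same form as $Z$, with $D$ replaced by $D^C$. The lemma follows by induction on $s$ and the naturality of connecting maps.
\end{proof}

\begin{prop*}
For each $s$ there is a $C$ such that, for every regular ideal $K$ of height $h$ and size at most $L$, and for every $k\in\Z$,
\begin{equation}\label{size}
\mathrm{length}\ \HH^{s,k}(A/K)\leq C(\log L)^{s+h}.
\end{equation}
\end{prop*}

\begin{proof}
Filtering by powers of $p$ costs a factor of at most $\log_pL$, so we may assume $p\in K$ and aim for the exponent $s+h-1$. By periodicity we may assume $L^C\leq k\leq L^{2C}$, with $C$ large. By Lemma \ref{efface}, $\HH^{s,k}(A/K)$ is then a quotient of $H^{s,k}(A/K)$. The $h-1$ long exact sequences leading from $A/p$ to $A/K$ bound the length of this group by that of $2^{h-1}$ groups $H^{s',k'}(A/p)$, with $s'\leq s+h-1$ and $k'\leq k$. Now apply Lemma \ref{line}.
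\end{proof}

\subsection{The $E_2$--term}\label{E2}

Fix $J$ of height $n\leq h$, and let $\ell$ be so large that $J$ has size at most $\ell$. Put $u_0=\ell$, $m_0=2$, and $m_j=\ell$ for $j\geq1$. Using Lemma \ref{primitive}, choose inductively powers $u_j\in J$ of $v_j$, for $1\leq j<n$, such that $u_j$ is primitive modulo
$$J'_j=\bigl(u_0^{m_0+1},\dots,u_{j-1}^{m_{j-1}+1}\bigr)$$
and $J'=J'_n$ has size at most $\ell^C$. Let $\delta_j$ be the connecting map of
$$0\longrightarrow A/J'_j\xrightarrow{\ u_j^{m_j+1}\ }A/J'_j\longrightarrow A/J'_{j+1}\longrightarrow0.$$

Let $K$ be a regular ideal of height $h$ and size at most $L$ whose first $n$ generators are those of $J'$. For $h=n$ this means $K=J'$, and we take $L=\ell^C$. Define the $\delta$--functor
$$T^{s,k}(Z)=\HH^{s,k}\bigl(Z\otimes^{\mathbb L}_AA/K\bigr).$$
It receives a natural map from $\HH$, and it is periodic in $k$, naturally in $Z$, with period $(q-1)L^{h+2}$. For fixed $s$, the bound \eqref{size} and the long exact sequences show that $T^{s,k}(A/J'_j)$ has length at most $C(\log L)^C$.

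Each argument below starts from a class of weight $k$ and passes through $n$ groups $T^{s'}(A/J'_j)$, in weights that differ from $k$ by amounts independent of $k$. Call $k$ \emph{bad} if one of these weights is $m_j$--exceptional for the action of $u_j$ on the corresponding group. For $j=0$, the exceptional weights are multiples of $\ell$, by \eqref{exponent}. For $j\geq1$, Lemma \ref{towers} applies. So the bad weights form a periodic set, and
\begin{equation}\label{bad}
\text{any $N\geq\ell^C$ consecutive weights include at most }\frac{CN(\log L)^C}{\ell}\text{ bad ones.}
\end{equation}
For $h=n$, the period is at most $\ell^C$, and the density is at most $\ell^{-1/2}$ once $\ell$ is large. Hence a set of weights which are bad for every large $\ell$ is thin.

\begin{lem}\label{descent}
Let $y\in\HH^s(A/J)$, and let $y_n$ be its image in $T^s(A/J')$, under the inclusion $A/J\subset A/J'$ of subcomodules of $N^n$. If $y_n\neq0$ and the weight is not bad, then $\delta_0\cdots\delta_{n-1}y_n\neq0$ in $T^{s+n}(A)$.
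\end{lem}

\begin{proof}
Put $y_j=\delta_j\cdots\delta_{n-1}y_n$. We show that $y_j=0$ implies $y_{j+1}=0$. Abbreviate $u=u_j$, $m=m_j$ and $H=T^{s+n-j-1}(A/J'_j)$.

Let $J''\subset J$ be obtained from $J'$ by replacing the generator $u^{m+1}$ by $u$. The inclusion $A/J\subset A/J'$ factors through multiplication by $u^m$ from $A/J''$ to $A/J'$. This map extends to the short exact sequences defining $\delta_{n-1},\dots,\delta_{j+1}$. So $y_{j+1}$ is the image of a class $\tilde y\in T(A/(J'_j,u))$ under multiplication by $u^m$, and $y_j$ is the boundary of $\tilde y$.

If $y_j=0$, then $\tilde y$ is the reduction of some $z\in H$, and $y_{j+1}$ is the reduction of $u^mz$ modulo $u^{m+1}$. As the weight is not bad, $z\in uH+\ker u^m$. Thus $u^mz\in u^{m+1}H$, and $y_{j+1}=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{alg}, part (i):}]
Take $h=n$. If $y\in\HH^s(A/J)$ has nonzero image in $H^s(M^n)$, then it has nonzero image in $\HH^s(A/J')$. For $Z=A/J'$, the composite
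$$Z\longrightarrow Z\otimes^{\mathbb L}A/K\longrightarrow Z\otimes A/K=Z$$
is the identity. Hence $y_n\neq0$. The class of Lemma \ref{descent} is the image of $c(y/J)$ in $T^{s+n}(A)$. So $c(y/J)$ can vanish only if its weight is bad for every large $\ell$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{alg}, part (ii):}]
Take $h=n$, and let $K^\vee=\mathbb R\mathrm{Hom}_A(A/K,A)$, formed in the derived category of comodules. Dualizing the sequences that define the $\delta_j$, one after another, identifies $K^\vee$ with a weight shift of $A/K[-n]$. It also identifies the map $K^\vee\to A$ with $\pm\delta_0\cdots\delta_{n-1}$. Thus
$$T'(Z)=\HH(Z\otimes^{\mathbb L}K^\vee)$$
is a regrading of $T$, with a natural map to $\HH(Z)$. This map is onto for $Z=A/J'$, since the composite $Z=\mathrm{Hom}(A/K,Z)\to\mathbb R\mathrm{Hom}(A/K,Z)\to Z$ is the identity.

Let $x\in\HH^{s+n,k}(A)$, where $k$ is not bad. Lift its reduction modulo $J'$ to $x_n\in T'(A/J')$. We construct classes $x_j\in T'(A/J'_j)$, by downward induction, which all have the same image in $T'(A/J)$.

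Suppose $x_{j+1}$ is given, and put $u=u_j$, $m=m_j$. Let $\bar x$ be the reduction of $x_{j+1}$ to $T'(A/(J'_j,u))$. The boundary of $\bar x$ in $T'(A/J'_j)$ is killed by $u$, and it equals $u^m\delta_jx_{j+1}$. As $k$ is not bad, this boundary vanishes. So $\bar x$ lifts to a class $x_j$, which has the required image because $u\in J$.

Finally, $x_0\in T'(A)\cong\HH^s(A/K)$ defines a class of $H^{s,k}(M^n)$ whose image under $c$ agrees with $\pm x$ in $\HH^{s+n,k}(A/J)$. The opposite inclusion of images is clear.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{higher}:}]
For $h=n$ this follows from Theorem \ref{alg}(i), because $v_n^{bt}/J$ is nonzero in $H^0(M^n)$. Let $h>n$. Given $N$, let $\ell$ be as large as possible subject to the condition $N\geq\ell^C$ of \eqref{bad}, with $C$ so large that $J'$ has size at most $N$. By Lemma \ref{primitive} we can choose $K$ of size $L\leq N^C$ in which the exponent of $v_n$ exceeds $bN$.

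Take $y=v_n^{bt}$ with $t\leq N$. The image of $y_n$ in $\HH^0(A/J'\otimes A/K)=\HH^0(A/K)$ is a monomial which is nonzero in $E_*/K$. So $y_n\neq0$. By Lemma \ref{descent}, $\eta(y/J)$ has nonzero image in $\HH^n(A)$ unless its weight is bad. By \eqref{bad}, this happens for $O(N(\log N)^C/\ell)=O(N^{1-\delta})$ values of $t$.
\end{proof}

\subsection{Homotopy groups}

From now on $h=n$. Let $R=E(n)$ be the Johnson--Wilson spectrum. We work in the thick subcategory $\mathcal C$ of $R$--local spectra generated by $S=L_nS^0$, suppress $L_n$, and write $D$ for duality in $\mathcal C$.

The $R$--based Adams spectral sequence is multiplicative and convergent. As a consequence of the Hopkins--Ravenel theorem, there is a constant $\nu$ such that $E_\nu^{s,*}=0$ for $s\geq\nu$, for all objects at once; see \cite[Ch.~8]{Orange} and \cite[\S6]{HSt}. Thus homotopy classes of filtration $\geq\nu$ vanish, and classes surviving to $E_\nu$ are permanent cycles. If $R_*V=R_*/K$ with $K$ regular of height $n$, then the $E_2$--term of $V$ is $\HH^{*,*}(A/K)$, by \eqref{morava} and \cite{HSa}.

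Call $W\in\mathcal C$ \emph{$(j,\ell)$--torsion} if $J_j(\ell)$ annihilates $R_*(W\wedge W')$ for all $W'\in\mathcal C$. Equivalently, $J_j(\ell)$ annihilates the ring $R_*(DW\wedge W)$, so the condition is preserved by duality. A finite spectrum of type at least $n$ is $(n,\ell)$--torsion for large $\ell$. An $(n,\ell)$--torsion object is $E(n-1)$--acyclic and dualizable, hence $K(n)$--local.

\begin{lem}\label{selfmaps}
Put $\gamma=n+2+2\nu$, and let $W$ be $(j,\ell)$--torsion with $0\leq j\leq n$. Then $W$ has a self map $x$ with the following properties.
\begin{itemize}
\item[\textup{(a)}] If $j=0$, then $x$ is multiplication by $\ell^\gamma$. If $j\geq1$, then the Hurewicz image of $x$ in $R_*(DW\wedge W)$ is $v_j^{\ell^\gamma}\cdot1$.
\item[\textup{(b)}] If $j<n$, then $x\wedge W'$ is null for every $(j+1,\ell)$--torsion $W'$.
\item[\textup{(c)}] If $j<n$ and $1\leq m\leq\ell^a$, then the fibre of $x^m$ is $(j+1,\ell')$--torsion, where $\ell'\leq\ell^C$ with $C$ depending only on $a$, $n$ and $p$.
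\end{itemize}
\end{lem}

\begin{proof}
Let $j\geq1$ and $B=DW\wedge W$. By Lemma \ref{primitive}, $\xi=v_j^{\ell^{n+2}}\cdot1$ is primitive in $R_*B$. It is central in the $E_2$--term of $B$, which is killed by $\ell$. If a power $\zeta$ of $\xi$ survives to $E_r$, then $d_r(\zeta^\ell)=\ell\zeta^{\ell-1}d_r\zeta=0$. So $\xi^{\ell^\nu}$ is the Hurewicz image of some $x'\in\pi_*B$. For $j=0$, put $x'=\ell^{n+2+\nu}$. In both cases let $x=(x')^{\ell^\nu}$. This proves (a).

For $W'$ as in (b), the image of $x'$ in the ring $\pi_*(DW\wedge W\wedge DW'\wedge W')$ has zero Hurewicz image. It therefore has positive filtration, and its $\nu$th power vanishes.

For (c), the $R$--homology of $\mathrm{fib}(x^m)\wedge W'$ is an extension of the kernel by the cokernel of $x^m$ on $R_*(W\wedge W')$. So it is killed by $J_j(\ell)^2$ and by the square of the scalar through which $x^m$ acts.
\end{proof}

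Now let $f\colon Y\to X$ be a map of finite spectra, where $X$ has $r\geq1$ cells and $Y$ has type at least $n$. Let $\ell$ be so large that $Y$ is $(n,\ell)$--torsion. Put $m_0=2\nu r$, and $m_j=\ell$ for $j\geq1$. We construct a factorization
\begin{equation}\label{chain}
Y\longrightarrow W_n\longrightarrow W_{n-1}\longrightarrow\cdots\longrightarrow W_0=X
\end{equation}
of $f$, in which $W_j$ is $(j,\ell_j)$--torsion with $\ell\leq\ell_j\leq\ell^C$. Given $W_j$, let $x_j$ be the self map from Lemma \ref{selfmaps}, and write $W_j[m]$ for the fibre of $x_j^m$. Since $x_j\wedge DY$ is null, the map $Y\to W_j$ lifts to $W_j[1]$. We set $W_{j+1}=W_j[m_j+1]$ and use the composite
\begin{equation}\label{lift}
Y\longrightarrow W_j[1]\longrightarrow W_j[m_j+1].
\end{equation}

Next we construct a test object $V=V_n$. Start with $V_0=S$, and let $V_{j+1}$ be the cofibre of the self map of $V_j$ given by Lemma \ref{selfmaps}, applied with a parameter between $\ell_n$ and $\ell^C$. By part (b), each of these self maps becomes null after smashing with $W_n$. Hence $W_n\to W_n\wedge V$ is split injective, and dually $DW_n\wedge DV\to DW_n$ is split surjective.

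By part (a) and Lemma \ref{primitive}, $R_*V=R_*/K$ for a regular ideal $K$ of size at most $\ell^C$. Dualizing the cofibre sequences shows that $R_*DV$ is a shift of the same comodule. The case $j=n$ of Lemma \ref{selfmaps} gives $V$, and hence $DV$, a self equivalence of positive degree at most $\ell^C$.

By \eqref{size} and the vanishing line, all homotopy groups of $V$ and $DV$ have length at most $C(\log\ell)^C$. As $W_j$ has at most $2^jr$ cells, a bound of the same form holds for
\begin{equation}\label{groups}
\pi_*(W_j\wedge V)\qquad\text{and}\qquad\pi_*(DW_j\wedge DV).
\end{equation}
These groups are periodic, compatibly with the actions of $x_j$ and $Dx_j$. For $j\geq1$, Lemma \ref{towers} shows that their $m_j$--exceptional degrees have density at most $C(\log\ell)^C/\ell$. For $j=0$, we use \eqref{exponent} and the vanishing line: outside $\nu r$ residue classes modulo $2\ell$, the groups \eqref{groups} are killed by $\ell^{2\nu r}$, hence by $x_0^{m_0}$.

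As in \S\ref{E2}, we call $k$ bad if one of the translates of $k$ occurring in the argument is exceptional. A set of degrees which are bad for every large $\ell$ is again thin.

\begin{proof}[\textbf{Proof of Theorem \ref{top}, part (i):}]
The map to $L_{K(n)}X$ factors through $M_nX$, which gives one inclusion. Conversely, let $y\in\pi_kY$ map to zero in $\pi_kL_{K(n)}X$, where $k$ is not bad. Since $X\wedge V$ is $K(n)$--local, $y$ maps to zero in $\pi_k(W_0\wedge V)$.

Suppose that $y$ maps to zero in $\pi_k(W_j\wedge V)$ for some $j<n$. Then its image in $\pi_k(W_j[1]\wedge V)$ is the boundary of a class $z\in H=\pi_*(W_j\wedge V)$. By \eqref{lift}, its image in $\pi_k(W_{j+1}\wedge V)$ is the boundary of $x_j^{m_j}z$, in the cofibre sequence of $x_j^{m_j+1}$. As $k$ is not bad, $x_j^{m_j}z\in x_j^{m_j+1}H$. So this boundary vanishes.

By induction, $y$ maps to zero in $\pi_k(W_n\wedge V)$, and by the splitting it maps to zero in $\pi_kW_n$. Since $W_n$ is $E(n-1)$--acyclic, the map $Y\to M_nX$ factors through $W_n$. Hence $y$ maps to zero in $\pi_kM_nX$.
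\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{top}, part (ii):}]
Apply the construction to $DZ\to DX$ and dualize \eqref{chain}. With $U_j=DW_j$ and $y_j=Dx_j$, we obtain
$$X=U_0\longrightarrow U_1\longrightarrow\cdots\longrightarrow U_n\longrightarrow Z.$$
Here $U_{j+1}=U_j/y_j^{m_j+1}$, and the map $U_{j+1}\to Z$ factors through $U_j/y_j$.

Let $w\in\pi_kL_{K(n)}X$, where $k$ is not bad. Since $U_n$ is $K(n)$--local, $w$ maps to $\pi_kU_n$. By the splitting, its image lifts to some $w_n\in\pi_k(U_n\wedge DV)$.

Given $w_{j+1}\in\pi_k(U_{j+1}\wedge DV)$, consider its image in $\pi_k(U_j/y_j\wedge DV)$. The boundary of this image is killed by $y_j$, and it is $y_j^{m_j}$ times the boundary of $w_{j+1}$. As $k$ is not bad, it vanishes. So there is a class $w_j\in\pi_k(U_j\wedge DV)$ with the same image in $\pi_k(Z\wedge DV)$ as $w_{j+1}$.

In the end, $w_0\in\pi_k(X\wedge DV)$ and $w$ have the same image in $\pi_kZ$. The map $X\wedge DV\to X$ factors through $M_nX$, because $DV$ is $E(n-1)$--acyclic. This gives the nontrivial inclusion.
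\end{proof}

\subsection{The corollaries}

\begin{proof}[\textbf{Proof of Corollary \ref{exhaust}:}]
The second assertion follows from Theorem \ref{alg}(ii), since $H^{s-n}(M^n)=0$ for $s<n$. For the first, fix a large $\ell$. The proof of Theorem \ref{alg}(ii) shows that, for $k$ outside a set of density at most $\ell^{-1/2}$, the image of $\HH^{s,k}(A)$ in $\HH^{s,k}(A/J)$ is attained on $\HH^{s-n}(A/K)$.

The groups $\HH^{s-n,*}(A/K)$ are finite and periodic, and by \eqref{morava} they are obtained from $H^{s-n,*}(A/K)$ by inverting a power of $v_n$. So $H^{s-n}(A/K)\to\HH^{s-n}(A/K)$ is onto in all sufficiently large weights. By \eqref{diagram}, the exceptional $k$ therefore have upper density at most $\ell^{-1/2}$. Now let $\ell$ tend to infinity.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{stems}:}]
(i) A generalized Moore spectrum $V$ is an iterated cofibre of self maps inducing the generators of a regular ideal $J$, so that $BP_*V=A/J$. Put $Y=\Sigma^{-d}V$. We have $BP_*M_nS^0=\Sigma^{-n}M^n$; see \cite[Chs.~7, 8]{Orange}. Compare the cofibre sequences defining $V$ with those of the chromatic tower, one height at a time. This shows that the lift $Y\to M_nS^0$ of the projection to the top cell induces $x\mapsto\pm x/J$ in $BP$--homology.

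If $v$ induces $v_n^b$, the $t$th member of the family thus has Hurewicz image $\pm v_n^{bt}/J\neq0$ in $BP_*M_nS^0$. Apply Theorem \ref{top}(i) to $Y\to S^0$.

(ii) It suffices to treat $(\Z/p^a)^r$. By the periodicity theorem \cite{HS}, there is a generalized Moore spectrum $V'$ of type $n-1$ whose ideal begins with $p^{a_0}$ for some $a_0\geq a$, together with a self map $x$ inducing a positive power of $v_{n-1}$. Likewise, each $V'/x^e$ has a self map inducing a positive power of $v_n$; let $P(e)$ be its degree. Choose $e_1<\dots<e_r$, and the self maps, so that $e_{i+1}\equiv e_i$ modulo $P(e_i)$ and $P(e_i)$ divides $P(e_{i+1})$.

Let $Y_i$ be $V'/x^{e_i}$, desuspended to have its top cell in dimension zero, and let $Y=\bigvee_iY_i\to S^0$ be the sum of the projections. By these congruences, there is an infinite arithmetic progression of $k>0$ in which all $r$ periodic families have a member in $\pi_kY$. Their Hurewicz images in $M^n$ are monomials with denominator $p^{a_0}$ and distinct exponents of $v_{n-1}$, so they span a copy of $(\Z/p^{a_0})^r$.

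Pass to a subprogression avoiding the thin set of Theorem \ref{top}(i). Then the image of $\pi_kY$ in $\pi_kL_{K(n)}S^0$ is isomorphic to its image in $\pi_kM_nS^0$, and so has $(\Z/p^{a_0})^r$ as a quotient. The image of $\pi_kY$ in $\pi_kS^0_{(p)}$ lies in $F^n\pi_k$, while $F^{n+1}\pi_k$ maps to zero $K(n)$--locally. Thus $(\Z/p^a)^r$ is a subquotient of the finite abelian group $F^n\pi_k/F^{n+1}\pi_k$, and is therefore isomorphic to a subgroup of it.
\end{proof}

\end{document}
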